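\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\one}{\mathbf 1}
\newcommand{\CA}{\mathcal A}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Sym}{Sym}

\title{Weil classes and the Hodge conjecture for hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We show that the Hodge conjecture for smooth hypersurfaces in projective space implies the algebraicity of Weil classes on abelian varieties. This holds in every dimension, for every imaginary quadratic field and, more generally, for every abelian CM field. So if Weil's candidates \cite{W} for a counterexample do fail to be algebraic, then there is a counterexample among hypersurfaces. The result is an implication between two open cases of the conjecture; no new cycle is constructed unconditionally.

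Our starting point is Beilinson's note \cite{Be} on the approach of Thomas \cite{T} and Green--Griffiths. There the Hodge conjecture becomes the problem of finding a singular divisor on which a given primitive class does not vanish. For suitable determinant classes, convolution on an elliptic curve supplies such a divisor, with ordinary double points only (see 4). To get a cycle from it, one must know that a certain motive without cohomology is numerically zero. This is what the hypersurfaces provide (see 3).

Several ideas are borrowed. Passing from generic hypersurfaces to other motives by nearby cycles is due to Ayoub \cite{A3}, who used it to study Schur finiteness. The lemma in 3 uses Voisin's spreading argument \cite{V}. The theorem in 4 is modelled on Laumon's product formula \cite{L}, with the convolution of \cite{KW} in place of the Fourier transform. The equivariant determinants of 5 were treated for curves by Schoen \cite{S}, and at the level of periods by Maillot and Roessler \cite{MR}.

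\subsection*{1. The statement}
Let $X\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d$ and even dimension $n$, and set $b:=\dim H^n(X,\Q)^{\rm prim}$. The line $\Lambda^bH^n(X,\Q)^{\rm prim}\subset H^{nb}(X^b,\Q)$ consists of Hodge classes. Consider the following case of the Hodge conjecture.

\smallskip
(Det) \emph{For every even $n\ge2$ there are infinitely many $d$ such that this line is algebraic for very general $X$.}
\smallskip

Let $F$ be a CM field and $A$ a complex abelian variety with $F\subset\mathrm{End}(A)_\Q$. One says that $A$ is of \emph{Weil type} if all embeddings of $F$ occur in $H^{1,0}(A)$ with the same multiplicity $p$. Then $\Lambda_F^{2p}H^1(A,\Q)\subset H^{2p}(A,\Q)$ consists of Hodge classes, the \emph{Weil classes}.

\begin{theorem}
Assume {\rm(Det)}. If $F$ is abelian over $\Q$, then the Weil classes on every abelian variety of Weil type for $F$ are algebraic.
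\end{theorem}

\begin{corollary}
The same conclusion follows from the Hodge conjecture for smooth hypersurfaces in projective spaces.
\end{corollary}

\begin{proof}
We deduce (Det) by the construction of \cite{SK}. Let $X_i=\{f_i=0\}\subset\PP_i$, $i=1,2$, be smooth of degree $d$, and set $Y:=\{f_1(x)+f_2(y)=0\}$. In the blow-up of $Y$ along $X_1\sqcup X_2$, the lines joining $X_1$ to $X_2$ form a divisor $J$. Let $j$ be its embedding and $q:J\to X_1\times X_2$ the projection. The divisor $J$ has degree $-d$ on each line, so $q_*j^*j_*q^*=-d$.

If $\alpha$ is a product of primitive classes, then $j_*q^*\alpha$ vanishes on the exceptional divisors $X_1\times\PP_2$ and $\PP_1\times X_2$, and it comes from a primitive class on $Y$. By iteration, a twist of $(H^n(X)^{\rm prim})^{\otimes b}$, for $X=\{f=0\}$, embeds in the cohomology of the smooth hypersurface $f(x_1)+\dots+f(x_b)=0$, with an algebraic left inverse.
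\end{proof}

\begin{remark}
For imaginary quadratic $F$, Markman \cite{Ma} proved that Weil classes are algebraic on fourfolds and split sixfolds. The preprints \cite{O1}, \cite{O2} treat CM abelian varieties and split eightfolds. None of this is used below. The earlier conditional results in all dimensions (\cite{Ab}, \cite{An}) cover all Hodge classes on abelian varieties, but they assume a variational or standard conjecture for families of abelian varieties themselves. Hypothesis (Det) says nothing about abelian varieties.
\end{remark}

\begin{question}
Does (Det) imply the Hodge conjecture for all abelian varieties? We need $F$ to be abelian because 5 deals only with automorphisms of finite order.
\end{question}

\subsection*{2. Numerical motives and nearby cycles {\rm(\cite{A1}, \cite{A2}, \cite{Bo})}}
All fields contain $\C$, and motives have coefficients in $\bar\Q$. Let $\DM(S)$ be the category of constructible motives on $S$, with its six functors and its Betti and $\ell$-adic realizations (\cite{A1}, \cite{A2}, \cite{A4}). Write $h(X)$, $h_c(X)$ for the two direct images of $\one_X$ on the ground field, and set $\LL:=\one(-1)[-2]$. A subscript $\chi$ denotes an isotypic part, and a superscript $-$ the anti-invariant part for an involution.

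The category $\CN(k)$ of numerical motives is semisimple \cite{J}, so $K^b(\CN(k))$ is the category of its graded objects. The weight complex functor \cite{Bo} is symmetric monoidal \cite{Ao}. It gives an exact tensor functor
\[ \nu:\DM(k)\to K^b(\CN(k)), \]
which commutes with field extensions and is the evident functor on Chow motives.

An object $V$ of $K^b(\CN(k))$ is \emph{even} if some $\Lambda^jV$ vanishes, and \emph{odd} if some $\Sym^jV$ does. In these cases $r:=\pm\dim V$ is a nonnegative integer, and $V=0$ if $r=0$. The object $\det V:=\Lambda^rV$, respectively $\Sym^rV$, is invertible. Parity is additive in tensor products (\cite{AK}, \S9). A Chow motive with cohomology only in degree $n$ has numerically the parity of $n$.

Let $\Pi$ be the group of invertible objects of $\CN(\C)$ modulo $\LL$, written additively. Define $\Ber:K_0(\CN(\C))\to\Pi$ on simple objects as $\det$ for even ones, $-\det$ for odd ones, and $0$ for any others. For $P\in\DM(\C)$ set $\Ber P:=\Ber[\nu P]$. This is additive in triangles and unchanged by Tate twists. It equals $\pm\det\nu P$ (forget the shift) when $\nu P$ is even or odd.

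Let $O$ be the local ring of a smooth $k$-curve at a $k$-point, with uniformizer $t$ and fraction field $K$. For a quasi-projective $O$-scheme $X$, with fibers $j:X_K\to X$ and $i:X_0\to X$, one has the nearby cycles functor $\Psi:\DM(X_K)\to\DM(X_0)$. We use the following properties (\cite{A1} ch.~3, \cite{A2} \S\S10--11, \cite{A4}).

(a) $\Psi$ commutes with proper direct images, smooth pull-backs, extensions of $k$, and realizations. For $k=\C$ it is unchanged by finite extensions of $K$. There is a natural map $i^*\to\Psi j^*$, which is an isomorphism on $\one$ where $X$ is smooth over $O$. For $X=\mathrm{Spec}\,O$, $\Psi$ is a tensor functor.

(b) The functor $i^*j_*$ is the fiber of the monodromy map $\Upsilon\to\Upsilon(-1)$, where $\Upsilon$, the unipotent part, is a direct summand of $\Psi$. So for $P\in\DM(K)$, the vanishing of $\nu\Psi P$ implies that of $\nu i^*j_*P$.

(c) If $X$ is semistable and $X_0=Y_1\cup Y_2$ with $Y_i$ smooth, then $(\Psi\one)|_{Y_1}$ is the $*$-extension of $\one$ from $Y_1\smallsetminus Y_2$. Consequently the stalk of $\Psi\one$ at a nondegenerate critical point $x$ is the motive of an affine quadric (put $t=s^2$ and blow up $x$). For $k=\C$ it is $\one\oplus\Phi_x$, where $\Phi_x$ is a shifted power of $\LL$.

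\smallskip
Let $S$ be a variety. We call $P\in\DM(S)$ \emph{$n$-interior} if its identity factors as
\[ P\to\rho_!\one\to\rho_*\one\to P. \]
Here $\rho:U\to S$ is a map from a smooth affine variety of pure dimension $n$ with stably trivial tangent bundle, and the middle arrow forgets supports. The property passes to summands and to external products. By Artin vanishing, an $n$-interior motive over a field has cohomology only in degree $n$. We need three observations.

(i) It is enough that $[T_U]\in K_0(U)$ come from a smooth curve. Indeed, then $[T_U]=n-1+[\CA]$ for a line bundle $\CA$ with $([\CA]-1)^2=0$. Let $U'\to U$ be the double cover branched along a general section of $\CA^2$. Then $[T_{U'}]=[T_U]+[\CA]-[\CA^2]=n$, and $\one_U$ is a summand of the direct image of $\one_{U'}$.

(ii) Let $q:Z\to Z_0$ be a double cover of smooth varieties, and $j$ the embedding of the complement of the ramification divisor. Then $(q_*j_!\one)^-=(q_*\one)^-=(q_*j_*\one)^-$, since the involution acts trivially on both restrictions of $\one$ to that divisor.

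(iii) For an abelian variety $A$ over a field, $h^1(A)$ is $1$-interior. Indeed, it is a summand of $h^1(C)$ for a smooth curve $0\in C\subset A$, and one applies (i) to $U=C\smallsetminus\{0\}$.

\subsection*{3. Parity}
Let $K$ be the function field of a smooth complex curve, and $\Psi$ the nearby cycles at one of its points.

\begin{theorem}
Assume {\rm(Det)}. If $P\in\DM(K)$ is $n$-interior, then $\nu\Psi P$ has the parity of $n$. In particular, $\nu\Psi P=0$ if $P$ has zero realization.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to an affine hypersurface.} We may assume that $n$ is even. Otherwise tensor $P$ with $h^1$ of an elliptic curve, and use that $\one$ is a summand of $h^1\otimes(h^1)^\vee$.

Embed $U$ in $\mathbb A^r$ with $r$ so large that the conormal bundle is free. Lift a basis to functions. They generate the ideal of $U$ on some neighborhood $\{e\ne0\}$. After adding a variable $w$ and the equation $we=1$, we may therefore assume that $U$ is a transversal complete intersection $u_1=\dots=u_c=0$ in $\mathbb A^r$, with $c\ge1$.

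Consider the smooth hypersurface $H:=\{z^2=1+\sum y_iu_i\}\subset\mathbb A^{r+c+1}$, of dimension $n+2c$, with the involution $z\mapsto-z$ and the projection $\pi:H\to\mathbb A^r$. We claim that $(\pi_!\one)^-\to(\pi_*\one)^-$ is an isomorphism, both sides being $\one_U\otimes\LL^c$. Off $U$ both sides vanish, since $\pi$ is there an affine space bundle. Near $U$ the map $u$ is smooth, so smooth base change reduces us to $u=\mathrm{id}_{\mathbb A^c}$. Then $H$ is an affine quadric, and $h_c(H)^-=h(H)^-=\LL^c$.

Thus, after twisting $P$ and renaming, we may assume that $U=\{f=0\}\subset\mathbb A^{n+1}_K$ is a smooth hypersurface of even dimension $n\ge2$. Set $m:=\deg f$.

\emph{Step 2: a degeneration.} Put
\[ f_\varepsilon(x):=\varepsilon^{m+1}f(x/\varepsilon)+g_0(x), \]
where $g_0$ is a general form of degree $m+2$ over $\C$. By Bertini, $\{f_\varepsilon=0\}$ is smooth over $K(\varepsilon)$. For $\varepsilon=0$ it is the cone over the smooth hypersurface $Y:=\{g_0=0\}\subset\PP^n$. So the ideal $I:=(f_\varepsilon,\partial_xf_\varepsilon)$ in the local ring of $K[x,\varepsilon]$ at the origin is primary to the maximal ideal $\mathfrak m$. Fix $m_0>m+2$ with $\mathfrak m^{m_0}\subset\mathfrak mI^2$.

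For $d\ge m_0+3$, let $\mathbf A$ be the space of complex polynomials $g(x)$ whose monomials have degrees in $[m_0,d]$. Set $k:=\C(\mathbf A)$ and $K':=K(\mathbf A)$. For generic $g$, the equation $f_\varepsilon+g=0$ defines a smooth projective hypersurface $X$ of degree $d$ over $K'(\varepsilon)$. Its fiber $X_0=\{g_0+g=0\}$ at $\varepsilon=0$ is defined over $k$ and is singular only at the origin. The blow-up $\tilde X_0$ of the origin is smooth, with exceptional divisor $Y$. We record two facts about $\Psi_\varepsilon h(X)\in\DM(K')$.

First, $P_{K'}$ is a summand of it. Indeed, blow up the point $x=\varepsilon=0$. In the chart $x=\varepsilon y$ the new model has equation $f(y)+\varepsilon(\cdots)=0$. So $U_{K'}$ is open in its special fiber, and the model is smooth along it. By (a), $h_c(U_{K'})\to h(U_{K'})$ factors through $\Psi_\varepsilon h(X)$.

Second, in the original model, $\Psi_\varepsilon h(X)$ is an extension of the stalk $\Theta$ of $\Psi_\varepsilon\one$ at the origin by $h_c(\tilde X_0\smallsetminus Y)$. The stalk $\Theta$ comes from a motive over $K$ which does not depend on $d$. Indeed, $g\in\mathfrak mI^2$, so by Tougeron's implicit function theorem (\cite{Ar}, 5.10--5.11) the equation
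\[ (1+a_0)f_\varepsilon(x+a)=f_\varepsilon(x)+g(x) \]
has a solution with $a_0,a_i\in\mathfrak mI$ in the henselian local ring. Hence the models $f_\varepsilon+g=0$ and $f_\varepsilon=0$ are \'etale locally isomorphic at the origin.

Let $M$ be the primitive part of $h(X)\otimes\LL^{-n/2}$, of rank $b$, and let $s$ be the Artin motive whose realization is the determinant of that of $M$. Set
\[ V:=\nu\Psi\Psi_\varepsilon M,\qquad s_0:=\Psi\Psi_\varepsilon s. \]
By the second fact, every simple summand of $V$ is, up to shift and twist, a summand of $R:=h(\tilde X_0)\oplus R_0$, where $R_0$ is a Chow motive defined over $\C$. Also, $s_0$ is the character by which $\mathrm{Gal}(\bar k/k)$ acts on the determinant of the cohomology of $\tilde X_0$.

\emph{Step 3: monodromy.} Away from the origin, $\mathbf A$ separates $2$-jets and pairs of $1$-jets. So outside codimension two in $\mathbf A$, the variety $\tilde X_0$ is smooth or has one node. Since $\mathbf A$ is simply connected, the monodromy is generated by Picard--Lefschetz reflections of $H^n(\tilde X_0)$. Each of them acts on $s_0$ by $-1$.

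Let $b'$ be the dimension of the span of the vanishing cycles. We claim that $b-b'$ is bounded above independently of $d$. By Step 2, this is true of $b-b_n(\tilde X_0)$. The number $b_n(\tilde X_0)-b'$ is the dimension of the monodromy invariants. By the theorem of the fixed part, these come from the total space of the family over $\mathbf A$. That space is smooth. It is the union of the divisor $Y\times\mathbf A$ and an affine space bundle over $\PP^{n+1}\smallsetminus\{0\}$, so its Betti numbers are bounded. The claim follows.

Next,
\begin{equation}
s_0\ \text{ does not embed in }\ H^*(R)^{\otimes r}\ \text{ if }\ r<b'.
\end{equation}
To see this, extend independent vanishing cycles $v_1,\dots,v_{b'}$ to a basis of $H^*(R)$. The reflection in $v_i$ acts trivially modulo $v_i$. So a tensor which it sends to its negative vanishes modulo $v_i$; that is, each of its basis monomials involves $v_i$. A monomial of length $r<b'$ cannot involve all the $v_i$.

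\emph{Step 4.} Fix $j$ larger than the bound for $b-b'$. Then choose $d\ge\max(2j,m_0+3)$ as in (Det). By the first fact in Step 2, $(\nu\Psi P)_k\otimes\LL^{-n/2}$ is the sum of a summand $V'$ of $V$ and some powers of $\LL$. By the lemma below, $s_0\otimes\Lambda^jV'$ is a summand of $V^{\otimes(b-j)}$.

If $\Lambda^jV'\ne0$, we get a numerically nontrivial morphism $s_0\otimes R_1\to R^{\otimes(b-j)}$, where $R_1$ is a Chow motive defined over $\C$. It is then homologically nontrivial, which contradicts (1). So $V'$ is even, and therefore $\nu\Psi P$ is even.
\end{proof}

\begin{lemma}
Suppose that the determinant line is algebraic for very general hypersurfaces of degree $d$ and dimension $n$, and that $2j\le d$. Then for every smooth such hypersurface over an extension of $\C$, the Chow motive $s\otimes\Lambda^jM$ is a summand of $M^{\otimes(b-j)}$.
\end{lemma}

\begin{proof}[Proof of Lemma]
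By specialization of cycles, we may take for $X$ the generic hypersurface. Since Hilbert schemes have countably many components, the determinant line is algebraic over a finite extension. Galois averaging gives a morphism $s\to\Lambda^bM$ with nonzero realization. Contracting it by means of $M=M^\vee$, we get morphisms
\[ s\otimes\Lambda^jM\to M^{\otimes(b-j)}\to s\otimes\Lambda^jM \]
whose composition has nonzero realization. It remains to check that every endomorphism of $\Lambda^jM$ is a scalar.

Any $d+1$ or fewer distinct points impose independent conditions on forms of degree $d$. So the $2j$-th fiber power of the universal hypersurface is a projective bundle over each diagonal stratum of $(\PP^{n+1})^{2j}$. Hence $CH(X^{2j})_\Q$ is spanned by monomials in the hyperplane classes, pushed forward from partial diagonals.

Project such a class to $M^{\otimes2j}$. It is killed if its partition has a block of size one. A block of size $a\ge2$ contributes codimension at least $(a-1)n\ge an/2$. So in codimension $nj$ only products of $j$ disjoint diagonals survive. After antisymmetrization in the first $j$ and in the last $j$ factors, each of them gives $0$ or $\pm\mathrm{id}$.
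\end{proof}

\subsection*{4. Convolution and determinants}
Let $E$ be a complex elliptic curve, $Z$ a smooth projective variety of pure positive dimension, and $\pi:Z\to E$ a map with only nondegenerate critical points. Let a finite abelian group $G$ act on $Z$ over $E$, and let $\chi$ be a character of $G$. Let $W\in\DM(Z)$ be a $G$-equivariant summand of the motive of a smooth projective $Z$-scheme, with invertible fibers.

Call an orbit of critical points \emph{active} if the stabilizer acts by $\chi$ on the line of vanishing cycles of $W$. Let $x_1,\dots,x_r$ represent the active orbits.

\begin{theorem}
Suppose that $P:=(\pi_*W)_\chi$ is $n$-interior. Then the Chow motive $R\Gamma(E,P)$ has cohomology only in degree $n$, of dimension $r$. If {\rm(Det)} holds, then in $\Pi$
\begin{equation}
\det\nu R\Gamma(E,P)=W_{x_1}+\dots+W_{x_r}.
\end{equation}
\end{theorem}

\begin{proof}
We begin with Betti realizations. By the decomposition theorem, $P$ is a sum of shifted simple perverse sheaves. A simple local system on $E$ has rank one, and its twist by its inverse has cohomology in three degrees. Any other simple perverse sheaf has cohomology only in degree $0$. The dimension of that cohomology is the total dimension of its vanishing cycles, which is positive.

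For a local system $\xi$ of rank one, $H^*(E,P\otimes\xi)$ is a summand of both $H_c^*(U,\rho^*\xi)$ and $H^*(U,\rho^*\xi)$. So it lies in degree $n$. Hence $P[n]$ is perverse with no smooth constituent, and $\dim H^n(E,P\otimes\xi)=r$. We may assume that $r>0$.

Define $\sigma:Z^r\to E$ by $\sigma(z):=\sum\pi(z_i)$. Its critical points are the tuples of critical points of $\pi$, and they are nondegenerate. Let $\omega$ be the character $\chi^{\boxtimes r}\cdot\mathrm{sgn}^{n+1}$ of $\Omega:=G^r\rtimes S_r$, and set
\[ Q:=(\sigma_*W^{\boxtimes r})_\omega\in\DM(E). \]
Then $\nu R\Gamma(E,Q)=\det\nu R\Gamma(E,P)$, and $H^*(E,Q\otimes\xi)=\Lambda^rH^n(E,P\otimes\xi)$ is a line for every $\xi$. So the realization of $Q$ is a shifted simple perverse sheaf whose vanishing cycles have total dimension one.

This sheaf is supported at a point $c$. Otherwise it would come from an irreducible local system on $E$ minus a point, whose local monodromy $\alpha\beta\alpha^{-1}\beta^{-1}$ differs from $1$ by an operator of rank one. Then $\alpha\beta-\beta\alpha$ has rank one, so $\alpha$ and $\beta$ have a common eigenvector \cite{La}. The local system would have rank one and trivial local monodromy, a contradiction.

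Now we return to motives. The generic fiber of $Q$ is $(nr-1)$-interior, by means of the generic fiber of $U^r\to E$, and it has zero realization. By the theorem in 3, $\nu\Psi_cQ=0$. By 2(b), the composition $i_c^!Q\to R\Gamma(E,Q)\to i_c^*Q$ becomes an isomorphism after applying $\nu$. The object $\nu i_c^*Q$ is nonzero, since its dimension is $\pm1$, and $\nu R\Gamma(E,Q)$ is simple. So these two objects are isomorphic.

On $\sigma^{-1}(c)$, the restriction of $W^{\boxtimes r}$ and its nearby cycles differ only at the critical points $x$. By 2(c), we have in $K_0(\CN(\C))$
\[ [\nu R\Gamma(E,Q)]=[\nu i_c^*Q]-[\nu\Psi_cQ]=-\Big[\nu\Big(\bigoplus_x(W^{\boxtimes r})_x\otimes\Phi_x\Big)_\omega\Big]. \]
An $\Omega$-orbit contributes $(W^{\boxtimes r})_x\otimes\Phi_x$ if its stabilizer acts on this invertible motive by $\omega$, and contributes zero otherwise. The condition can be read off from the Betti realization. There the vanishing cycles of $Q$ form a line, so exactly one orbit of critical points of $\sigma$ satisfies it, and that orbit lies over $c$. The stabilizer of $(x_1,\dots,x_r)$ is the product of the stabilizers of the $x_i$. By Thom--Sebastiani its orbit is the one, and (2) follows.
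\end{proof}

\begin{remark}
For $W=\one$, the Betti part of the proof shows that the line $\Lambda^rH^n(Z)_\chi\subset H^{nr}(Z^r)$ restricts injectively to the nodal divisor $\sigma^{-1}(c)$. So it does not lie in the subspace $N_1$ of \cite{Be}. This does not use (Det).
\end{remark}

\subsection*{5. Abelian varieties with an automorphism}
Let $G$ be a finite cyclic group of automorphisms of an abelian variety $B$. Suppose that each element other than $1$ has finitely many fixed points, and that $T_0B$ carries a nondegenerate $G$-invariant quadratic form.

\begin{theorem}
If {\rm(Det)} holds, then $\Ber h(B)_\chi=0$ for every character $\chi$ of $G$.
\end{theorem}

\begin{proof}
We start with two remarks on pencils $Y_t$ with an action of a finite abelian group.

First, let $P_t$ be an isotypic part of $h(Y_t)$, and suppose that the generic fiber $P$ is interior. Then
\begin{equation}
\Ber P_t=0\ \text{ for almost all } t\quad\Longrightarrow\quad\Ber\Psi P=0.
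\end{equation}
Indeed, let $\Delta$ be the top exterior or symmetric power of $P$, according to parity. For almost all $t$ there are cycles $\LL^a\to\Delta_t\to\LL^a$ with nonzero composition. By countability they exist over a finite extension of $\C(t)$. So $\LL^a$ is a summand of $\nu\Psi\Delta$, which equals $\det\nu\Psi P$ by the theorem in 3. In particular, vanishing of $\Ber$ passes from general to all smooth members of such a family.

Second, let $Y_t=\{f_1f_2=tf_3\}$ be a projective family in a smooth variety, where the $f_i$ are invariant and their divisors $Y_i$ are smooth and transversal. Write $Y_{12}$, $Y_{123}$ for the intersections. Blowing up $Y_1\times\{0\}$ in the total space gives an equivariant semistable model. Its components are $Y_2$ and the blow-up of $Y_1$ along $Y_{123}$, and they meet in $Y_{12}$. By 2(c), on each isotypic part,
\begin{equation}
[\Psi h(Y_t)]=[h(Y_1)]+[h(Y_2)]-(1+\LL)[h(Y_{12})]+\LL[h(Y_{123})].
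\end{equation}

Let $\CL$ be the pull-back of a sufficiently ample line bundle on $B/G$. Let $\mathcal C$ consist of $B$ and of the transversal intersections of invariant sections of positive powers of $\CL$ on which $G$ acts freely. For $C\in\mathcal C$, let $\tilde C\to C$ be a double cover branched along a divisor in $\mathcal C$ cut out by an invariant section of $\CL^2$. Off the ramification divisor $\CL$ is trivial, so $h(\tilde C)^-$ is interior by 2(ii). We prove by induction on $\dim C$ that
\begin{equation}
\Ber h(\tilde C)^-_\chi=0,\qquad\Ber h(C)_\chi=0.
\end{equation}
This is clear in dimension $0$.

For the first equality we may take the branch divisor to be general. Choose a point $e\in E$ and line bundles $\CM$, $\CA$ on $E$ of degree at least $4$. Let $X\to C\times E$ be the double cover branched along the divisor $D$ of a general invariant section of $(\CL\boxtimes\CM)^2$. Let $Z_\CA\subset X$ be the preimage of the divisor $Y$ of a general invariant section of $\CL\boxtimes\CA$.

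The map $Z_\CA\to E$ has only nondegenerate critical points. Where $G$ acts freely, invariant sections separate $2$-jets. So there the critical points of $Y\to E$ and of $Y\cap D\to E$ are nondegenerate and distinct, which gives the assertion. The other points occur only for $C=B$, and they form finitely many curves $\{x\}\times E$. The divisor $Y$ meets these curves transversally, away from $D$. Near such a point $Y$ is the graph of a function on $B$ which is invariant under the stabilizer of $x$. Its Hessian is a general invariant quadratic form, hence nondegenerate.

Off the ramification divisor, $Z_\CA$ is affine and $\CL\simeq\CM^{-1}$, so the class of its tangent bundle comes from $E$. By 2(i) and 2(ii), the theorem in 4 applies to the group $G\times\{\pm1\}$ and $W=\one$. It gives $\Ber h(Z_\CA)^-_\chi=0$, and the same for $\CA(e)$.

Now degenerate $Z_{\CA(e)}$ in a general pencil to the union of $Z_\CA$ and the fiber $X_e=\tilde C$. In (4), $Y_{12}$ and $Y_{123}$ are double covers of members of $\mathcal C$ of smaller dimension. So (3), (4) and induction give the first equality in (5).

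For the second equality, take general invariant sections $f$ of $\CL$ and $g$ of $\CL^2$. Consider the double covers $Y_t=\{(w-f)(w+f)=tg\}$ of $C$, in the total space of $\CL|_C$. Since $h(Y_t)=h(C)\oplus h(Y_t)^-$, the first equality and (3) give $\Ber\Psi h(Y_t)_\chi=\Ber h(C)_\chi$. By (4) and induction, the left side is also $2\Ber h(C)_\chi$. So $\Ber h(C)_\chi=0$.
\end{proof}

\subsection*{6. Weil classes}
We prove the theorem in 1. The case $p=1$ is the Lefschetz $(1,1)$ theorem, so let $p\ge2$. After an isogeny, $O_F$ acts on $A$. Choose a polarization whose Rosati involution induces complex conjugation on $F$.

Write $h^1(A)=\bigoplus V_\tau$, the sum over the embeddings $\tau:F\to\bar\Q$. Each $V_\tau$ is odd of rank $2p$. The realizations of the invertible motives $D_\tau:=\Sym^{2p}V_\tau\subset h^{2p}(A)$ span the Weil classes over $\bar\Q$. So it suffices to show that $D_\tau=0$ in $\Pi$. The polarization gives $D_{\bar\tau}=-D_\tau$.

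\emph{Step 1: $D_\tau$ is killed by an integer $N>0$ which depends only on $F$ and $p$.} Embed $F$ in $\Q(\zeta)$, where $\zeta=e^{2\pi i/m}$. Set $B:=A\otimes_{O_F}\mathbb Z[\zeta]$ and $G:=\mu_m$. The space $T_0B$ is the sum of $p$ copies of each faithful character of $G$, so $B$ satisfies the conditions of 5.

We have $h^1(B)=\bigoplus_{a\in(\mathbb Z/m)^\times}V_a$, where $\zeta$ acts on $V_a$ by $\zeta^a$. Here $V_a\simeq V_\tau$, for $\tau$ the restriction to $F$ of $\zeta\mapsto\zeta^a$; write $D_a$ for this $D_\tau$. The motive $h(B)$ is the sum of the motives $\bigotimes_a\Sym^{i_a}V_a$. On such a summand $\zeta$ acts by $\zeta^{\sum ai_a}$, and the usual formulas for determinants give
\[ \Ber\bigotimes_a\Sym^{i_a}V_a=\sum_a\Big(\frac{i_a}{2p}\prod_{a'}(-1)^{i_{a'}}\binom{2p}{i_{a'}}\Big)D_a . \]
Thus the theorem in 5, together with $D_{-a}=-D_a$, is a system of integral linear equations for the $D_a$ which depends only on $m$ and $p$. It is enough to show that it has no nonzero complex solution.

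For $k$ prime to $m$,
\[ \sum_\chi\chi(\zeta^k)\Ber h(B)_\chi=-\prod_a(1-\zeta^{ka})^{2p}\cdot\sum_a\frac{\zeta^{ka}}{1-\zeta^{ka}}\,D_a . \]
So a solution is an odd function $a\mapsto D_a$ with $\sum_a\cot(\pi ka/m)D_a=0$ for all such $k$. For every odd Dirichlet character $\psi$ modulo $m$ one has
\[ \sum_k\psi(k)\cot(\pi k/m)=\frac{2m}{\pi}L(1,\psi)\ne0. \]
Hence all Fourier coefficients of a solution vanish. This proves Step 1.

\emph{Step 2: deformation.} The polarization defines a hermitian form on $H_1(A,\Q)$ of signature $(p,p)$ at every infinite place. As in \cite{D}, \S4, $A$ is a fiber of an abelian scheme of Weil type over a smooth connected arithmetic quotient $S$ of the corresponding domain.

By weak approximation, the form is an orthogonal sum of $p$ planes of signature $(1,1)$ at every place. So some fiber $A_0$ is isogenous to a product of varieties of Weil type with $p=1$, and for it $D_\tau=0$. The Baily--Borel boundary of $S$ has codimension at least $2p-1\ge3$. Therefore $A$ and $A_0$ lie over a smooth connected projective curve $C\subset S$.

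Let $W\in\DM(C)$ be the relative version of $D_\tau$ (\cite{DM}). We must show that $W_x\in\Pi$ does not depend on $x\in C$. For a divisor $\Delta=\sum n_xx$ write $W(\Delta):=\sum n_xW_x$.

\begin{lemma}
There is a dense open $C^\circ\subset C$ with the following property. Let $f:C\to\PP^1$ be a finite map with only simple ramification points, all in $C^\circ$, whose fibers over $0$ and $\infty$ are reduced and lie in $C^\circ$. Then $W(f^*0)=W(f^*\infty)$.
\end{lemma}

Grant the lemma. Let $\Delta\subset C^\circ$ be a reduced divisor of large degree. The lemma applies to the pencil spanned by $\Delta$ and a general member of $|\Delta|$. So $W(\Delta)$ depends only on the linear equivalence class of $\Delta$. This function of the class is additive, and it extends to a homomorphism $\mathrm{Pic}(C)\to\Pi$ which sends each $x\in C^\circ$ to $W_x$.

By Step 1 this homomorphism is killed by $N$. So it vanishes on the divisible group $\mathrm{Pic}^0(C)$, and $W_x$ is constant on $C^\circ$. For fixed $y$, the set of $x\in C$ such that $W_x$ is numerically isomorphic to $W_y$ is a countable union of closed subsets. Hence $W_x$ is constant on $C$, which proves the theorem.

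\begin{proof}[Proof of Lemma]
The generic fiber of $W$ is a summand of $(h^1)^{\otimes2p}$, so it is $2p$-interior by 2(iii). Spread this out over an affine open $C^\circ$. We get a smooth affine map $\rho:U\to C^\circ$, with stably trivial relative tangent bundle, such that the identity of $W|_{C^\circ}$ factors through $\rho_!\one\to\rho_*\one$.

The curve $\Gamma:y^2=x^6+1$ is a double cover of two elliptic curves $E_1$, $E_2$. The ramification points are the points $u_1,u_2$ over $x=0$ for $E_1$, and the points $v_1,v_2$ over $x=\infty$ for $E_2$. Choose $g:\Gamma\to\PP^1$ which has a simple zero at $u_1$ and simple poles at $u_2,v_1,v_2$. Multiply it by a constant so that $f$ and $g$ have no common branch point.

Then $Z_0:=C\times_{\PP^1}\Gamma$ is smooth, and both maps $Z_0\to E_i$ are simply ramified. Let $R$ be the ramification divisor of $Z_0\to\Gamma$. The two ramification divisors are
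\[ R_1=R+f^*0\times u_1+f^*\infty\times u_2,\qquad R_2=R+f^*\infty\times v_1+f^*\infty\times v_2. \]
They lie in the open set $Z_0^\circ$ of points which are \'etale over $C^\circ$. Choose a double cover $Z\to Z_0$ whose branch set $\Sigma$ contains $Z_0\smallsetminus Z_0^\circ$ and is disjoint from $R_1$ and $R_2$.

Pull $W$ back to $Z$. By 2(i) and 2(ii), the anti-invariant part of its direct image on $E_i$ is $(2p+1)$-interior, by means of $U\times_C(Z\smallsetminus\Sigma)$. The critical points of $Z\to E_i$ are nondegenerate, and there is one active orbit over each point of $\Sigma\cup R_i$. So (2) gives
\[ W(\Sigma)+W(R_1)=\det\nu R\Gamma(Z,W)^-=W(\Sigma)+W(R_2). \]
Therefore $W(f^*0)=W(f^*\infty)$.
\end{proof}

\end{document}
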